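\documentclass[oneside,10pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\Ball}{\mathbb B}
\newcommand{\B}{\mathcal B}\newcommand{\G}{\mathcal G}\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}\newcommand{\ad}{\operatorname{ad}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[The optimal condition for Moser's normal form]{The optimal arithmetic condition for Moser's normal form of analytic diffeomorphisms}
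\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in every dimension, the frequency vectors $\alpha$ for which Moser's normal form of real analytic diffeomorphisms holds. The answer is given by a number $\B(\alpha)\in[0,\infty]$, the size that a convex body needs in order to survive when each small divisor cuts off a cap in its own direction. The normal form holds with arbitrarily small loss of analyticity if and only if $\B(\alpha)=0$. It holds for perturbations of some analyticity width if and only if $\B(\alpha)<\infty$. The normal dynamics may have Jordan blocks. In particular, we obtain the optimal condition for the local analytic linearization of diffeomorphisms of $\T^n$, which extends Yoccoz's theorem on the circle.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction and results}

Let $\T^n=\R^n/2\pi\Z^n$ and consider the rotation $R(\theta)=\theta+\omega$, where $\omega=2\pi\alpha$ and $k\cdot\alpha\notin\Z$ for all $k\in\Z^n\setminus\{0\}$. Arnold \cite{Ar} proved that, if $\alpha$ is Diophantine and $F$ is a real analytic diffeomorphism close to $R$, then the equation
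\begin{equation}\label{arnold}
F\circ\varphi=\beta+\varphi\circ R
\end{equation}
is solved by some $\beta\in\R^n$ and some analytic $\varphi$ close to the identity. In 1967 Moser \cite{Mo} found the corresponding normal form for vector fields with a reducible invariant torus, and Wagener \cite{Wa} later allowed a non-diagonalizable normal part. Massetti \cite{Ma} established the normal form for diffeomorphisms of $\T^n\times\R^m$, with Diophantine frequencies and a diagonalizable normal part.

The Diophantine condition can be weakened. On the circle, Yoccoz \cite{Yo} showed that the exact condition for local analytic linearization is Bruno's:
\begin{equation}\label{bruno}
\sum_{p\ge0}2^{-p}\max_{0<|k|\le2^p}\log\frac1{|e^{ik\cdot\omega}-1|}<\infty .
\end{equation}
In higher dimension this condition is the classical sufficient one; see \cite{Ru} and, for a recent quantitative version on tori, \cite{CL}. Argentieri and Corsi \cite{AC} discovered that it is no longer necessary. By letting the loss of analyticity depend on the direction, they linearized diffeomorphisms of $\T^n$ under a weaker sufficient condition. The problem of finding the optimal condition is stated as open in both \cite{AC} and \cite{CL}.

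The purpose of this work is to give necessary and sufficient conditions, for the normal form and for the linearization problem.

\subsection*{The arithmetic condition}
Let $m\ge0$ and let $A\in\operatorname{GL}_m(\R)$ have eigenvalues $a_1,\dots,a_m$. Let $\mathcal M$ consist of $1$, the $a_i$ and the $a_i/a_j$. For $k\in\Z^n\setminus\{0\}$ put
\[
L(k)=\max_{\mu\in\mathcal M}\log\frac1{|e^{ik\cdot\omega}-\mu|},\qquad S_j=\{k\ne0: L(k)\ge2^j\}.
\]
Throughout, $|\cdot|$ is the Euclidean norm.

\begin{defn}\label{defB}
$\B(\alpha,A)\in[0,\infty]$ is the infimum of the numbers $b$ for which there are an integer $j_0$ and seminorms $b|\cdot|\ge N_{j_0}\ge N_{j_0+1}\ge\cdots$ on $\R^n$ with
\begin{equation}\label{cut}
N_j(k)-N_{j+1}(k)\ge2^j\qquad\text{for all }j\ge j_0,\ k\in S_j .
\end{equation}
When $m=0$, so that $\mathcal M=\{1\}$, we write $\B(\alpha)$.
\end{defn}

A seminorm is the support function of a symmetric convex set. Thus \eqref{cut} says that at step $j$ this set loses a cap of depth $2^j/|k|$ in the direction of each $k\in S_j$, and is never exhausted. If only balls are allowed, one recovers \eqref{bruno}. Hence Bruno vectors have $\B(\alpha)=0$, and for $n=1$ all other numbers have $\B(\alpha)=\infty$. For every $n\ge2$ there are non-Bruno vectors with $\B(\alpha)=0$. Moreover $\B(\alpha)\le\B(\alpha,A)\le5\B(\alpha)$ under the Melnikov condition
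\begin{equation}\label{mel}
\exists\,\gamma,\tau>0:\quad |e^{ik\cdot\omega}-\mu|\ge\gamma|k|^{-\tau}\qquad(k\ne0,\ \mu\in\mathcal M\setminus\{\pm1\}),
\end{equation}
which is automatic if the spectrum of $A$ is real. These facts are proved in the appendices.

\subsection*{The normal form}
Let $\T^n_s=\{|\Im\theta|<s\}$. Let $V_s$ be the space of real analytic maps $Q$ with $Q-\id$ holomorphic and bounded on $\T^n_s\times\{|r|<s\}$, where $r\in\C^m$. Sup norms are denoted $\|\cdot\|_s$. Following \cite{Ma}, $U(\alpha,A)$ is the set of analytic germs along $\T^n\times\{0\}$ of the form
\[
P(\theta,r)=(\theta+\omega+O(r),\,Ar+O(r^2)).
\]
Write $[f]$ for the average of $f$, and $\ad_AY=AY-YA$. Let $\G_s$ be the set of real maps
\[
G(\theta,r)=(\theta+u(\theta),\,R_0(\theta)+R_1(\theta)r)
\]
with coefficients holomorphic and bounded on $\T^n_s$, normalized by
\begin{equation}\label{norm}
[u]=0,\qquad [R_0]\perp\ker(A-I),\qquad [R_1]-I\perp\ker\ad_A .
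\end{equation}
The counter terms are $T_\lambda(\theta,r)=(\theta+\beta,\,b+(I+B)r)$, $\lambda=(\beta,b,B)\in\Lambda$. Here $\beta\in\R^n$, while $b$ and $B$ range over fixed complements of the images of $A-I$ and of $\ad_A$. For diagonalizable $A$ one may take the kernels, as in \cite{Ma}.

\begin{thm}[Normal form]\label{A}
There is $C=C(m)$ with the following property. Let $s>0$, $\sigma>C\B(\alpha,A)$ and $P^0\in U(\alpha,A)\cap V_{s+\sigma}$. On a neighborhood of $P^0$ in $V_{s+\sigma}$ there is an analytic map $Q\mapsto(G,\lambda)\in\G_s\times\Lambda$, sending $P^0$ to $(\id,0)$, such that, near $G(\T^n\times\{0\})$,
\[
Q=T_\lambda\circ G\circ P\circ G^{-1}\qquad\text{for some }P\in U(\alpha,A).
\]
If also $s>C\B(\alpha,A)$, the pair $(G,\lambda)$ is unique near $(\id,0)$.
\end{thm}

\subsection*{Optimality}
Our main results are the converses. Solutions $\varphi$ of \eqref{arnold}, and conjugacies, are understood to be continuous and homotopic to the identity.

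\begin{thm}\label{B}
Let $n\ge2$ and $\B(\alpha)=\infty$. For all $s,\eps>0$ there is a real analytic $F$ with $\|F-R\|_s<\eps$ which is $C^\infty$-conjugate to $R$, but for which \eqref{arnold} has no analytic solution, whatever $\beta$ is.
\end{thm}

\begin{thm}\label{C}
For $0<\vartheta<1$ there is $c(n,\vartheta)>0$ with the following property. Let $0<s<c(n,\vartheta)\B(\alpha)<\infty$. For every $\eps>0$ there is a real analytic $F$, conjugate to $R$, with $\|F-R\|_s<\eps$, such that no solution of \eqref{arnold} maps $\T^n_{\vartheta s}$ holomorphically into $\T^n_s$.
\end{thm}

\begin{cor}\label{D}
Let $n\ge2$ and let $A$ satisfy \eqref{mel}. The following are equivalent:
\begin{enumerate}
\item[(a)] $\B(\alpha)=0$;
\item[(b)] for all $s,\sigma>0$ and $P^0\in U(\alpha,A)\cap V_{s+\sigma}$, every $Q$ close to $P^0$ has a normal form with $(G,\lambda)\in\G_s\times\Lambda$, tending to $(\id,0)$ as $Q\to P^0$;
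\item[(c)] for all $s,\sigma>0$, every $F$ close to $R$ on $\T^n_{s+\sigma}$ having an orbit of rotation vector $\omega$ is conjugate to $R$ by a map $\varphi$ with $\|\varphi-\id\|_s\to0$ as $F\to R$.
\end{enumerate}
The following are also equivalent:
\begin{enumerate}
\item[(a$'$)] $\B(\alpha)<\infty$;
\item[(b$'$)] for some $s$ and all $P^0\in U(\alpha,A)\cap V_s$, every $Q$ close to $P^0$ in $V_s$ has an analytic normal form;
\item[(c$'$)] for some $s$, every $F$ close to $R$ on $\T^n_s$ having an orbit of rotation vector $\omega$ is analytically conjugate to $R$.
\end{enumerate}
\end{cor}

Property (b) is the existence statement of \cite{Ma}. The conclusion of \cite{AC} is (c) with $\sigma=s$, so by Theorems \ref{B} and \ref{C} every vector for which that conclusion holds has $\B(\alpha)=0$. We do not know whether values $0<\B(\alpha)<\infty$ occur, that is, whether (a) and (a$'$) differ. The optimality concerns $\alpha$; we make no such claim for the normal frequencies.

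The idea of a direction-dependent loss is due to \cite{AC}. Here it is expressed by convex weights and inserted in a Newton scheme with approximate inverse, in the manner of \cite{Ze}. The counterexamples are built by successive conjugations, as in \cite{AK}, with the help of two classical tools: Gaussian wave packets and a splitting of Cartan type.

Sections \ref{s2}--\ref{s4} prove Theorem \ref{A}. Sections \ref{s5} and \ref{s6} show how a small perturbation cuts prescribed caps off the domain of linearization. Section \ref{s7} deduces the remaining results.

\section{The normal form operator}\label{s2}

\subsection{Weighted norms}
A \emph{weight} is a norm $h$ on $\R^n$; a number $t>0$ stands for the weight $t|\cdot|$. Put $|f|_h=\sum_k|f_k|e^{h(k)}$. This is a Banach algebra norm, invariant under real translations, and
\begin{equation}\label{alg}
|\partial_if|_h\le\delta^{-1}|f|_{h+\delta},\qquad |e^{ik\cdot(\theta+u)}|_h\le e^{h(k)+|k||u|_h}.
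\end{equation}
Fix $s<s_1<s+\sigma$. All weights will satisfy $s\le h\le s_1$. In Sections \ref{s2}--\ref{s4}, the letters $K$ and $c$ denote constants independent of the weights and of the index $j$.

\subsection{The operator}
The unknown is $x=(G,p,\lambda)$, where $G$ satisfies \eqref{norm} and $p$ is a matrix function of $\theta$. Put $P_p(\theta,r)=(\theta+\omega+p(\theta)r,Ar)$, $Q_\lambda=T_\lambda^{-1}\circ Q$, and
\[
\phi(x)=\{Q_\lambda\circ G-G\circ P_p\},
\]
where braces denote truncation at order one in $r$. The equation $\phi(x)=0$ means that $G^{-1}\circ Q_\lambda\circ G=P_p+O(r^2)$. So normal forms of $Q$ correspond to zeros of $\phi$. For $Q=P^0$ there is a zero $x^0=(\id,p^0,0)$.

We allow complex $Q$ and $x$. The only compositions in $\phi$, apart from translation by $\omega$, are those of $Q$ and $\partial_rQ$ with $(\theta+u,R_0)$. Only first derivatives of $x$ occur. By \eqref{alg}, there is therefore $\eta>0$ such that $\phi$ is holomorphic in $(Q,x)$, with $|\phi(x)|_h\le K$, on twice the ball
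\begin{equation}\label{ball}
\|Q-P^0\|_{s+\sigma}\le\eta,\qquad |x-x^0|_h+|D(x-x^0)|_h\le\eta .
\end{equation}
If $x$ and $x+\dot x$ satisfy \eqref{ball}, Cauchy's inequality gives
\begin{equation}\label{taylor}
|\phi(x+\dot x)-\phi(x)-\phi'(x)\dot x|_h\le K(|\dot x|_h+|D\dot x|_h)^2 .
\end{equation}

\section{Difference equations}\label{s3}

We replace $\phi'(x)$ by an operator which ignores the divisors of $S_j$. Let $d=2m^2+2$.

\begin{prop}\label{lin}
Let $\B(\alpha,A)<\infty$ and let $\eta$ be small. For $(Q,x)$ as in \eqref{ball} and real $j\ge0$, there is an invertible operator $\A_j$ such that, if $0<\delta<1$ and $s\le h'\le h-\delta$,
\begin{align}
|\A_j^{-1}e|_{h'}&\le K\delta^{-c}e^{d2^j}|e|_{h'+\delta},\label{inv}\\
|(\phi'(x)-\A_j)\dot x|_{h'}&\le K\delta^{-c}\Big(|\phi(x)|_h+\sup_{k\in S_j}e^{h'(k)-h(k)}\Big)|\dot x|_h.\label{err}
\end{align}
It is holomorphic in $(Q,x)$ and real for real $(Q,x)$.
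\end{prop}

\begin{proof}
Write $\dot G=DG\cdot X$ with $X=(X_1(\theta),X_0(\theta)+X_2(\theta)r)$. The map $X\mapsto\dot G$ and its inverse are bounded for $|\cdot|_h$. Let $P=P_p$ and write $Q_\lambda\circ G=G\circ P+\phi(x)+S$, where $S=O(r^2)$ is a power series in $r$. Differentiating this identity along $X$, we get
\begin{multline*}
\phi'(x)\dot x=\big\{DG\circ P\cdot(DP\cdot X-X\circ P-(\dot pr,0))+DS\cdot X+\partial_\lambda Q_\lambda\circ G\cdot\dot\lambda\big\}\\
+\{D(\phi(x))\cdot X\}.
\end{multline*}
The last term gives the first term of \eqref{err}. Call the rest $\A\dot x$. Note that $\{DS\cdot X\}$ is linear in $r$ and involves only $X_0$. Multiply $\A\dot x=e$ by $-(DG\circ P)^{-1}$ and truncate. With $f^+=f(\cdot+\omega)$, this yields
\begin{equation}\label{system}
\begin{aligned}
X_0^+-AX_0+Z_0\dot\lambda&=e_0,\\
X_1^+-X_1-pX_0+Z_1\dot\lambda&=e_1,\\
X_2^+A-AX_2+DX_0^+\,p+WX_0+Z_2\dot\lambda&=e_2,
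\end{aligned}
\end{equation}
and a fourth equation which gives $\dot p$ explicitly in terms of $e$, $X$, $DX_1$ and $\dot\lambda$. The coefficients involve at most two derivatives of $x$. At $(P^0,x^0)$ we have $(Z_0,Z_1,Z_2)\dot\lambda=(\dot b,\dot\beta,\dot BA)$.

The three difference operators act on the $k$-th Fourier coefficient by
\[
e^{ik\cdot\omega}-A,\qquad e^{ik\cdot\omega}-1,\qquad Y\mapsto e^{ik\cdot\omega}YA-AY.
\]
Define $\A_j$ by replacing these multipliers by the identity for $k\in S_j=-S_j$. Then \eqref{err} is clear. By Cramer's rule, for $k\ne0$ the modified multipliers have inverses bounded by $Ke^{d2^j/2}$. By Lemma \ref{basic}(ii), these inverses are also bounded by $Ke^{s|k|/10}$, uniformly in $j$.

The non-zero modes of \eqref{system} now determine those of $X_0$, then those of $X_1$ and $X_2$, in terms of $e$ and of $\zeta=([X],\dot\lambda)$. The averages of \eqref{system} and the linearized conditions \eqref{norm} form a square linear system for $\zeta$.

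At $(P^0,x^0)$ the matrix of this system does not depend on $j$, and it is invertible. Indeed, let $e=0$. Then $(I-A)[X_0]+\dot b=0$ forces $\dot b=0$, and $X_0=0$ by \eqref{norm}. Next $\dot\beta=0$ and $X_1=0$. Finally $\dot B=\ad_A([X_2]A^{-1})$ forces $\dot B=0$ and $X_2=0$.

By the second bound on the inverse multipliers, the matrix at $(Q,x)$ differs from this one by $O(\eta)$, uniformly in $j$. So its inverse is uniformly bounded. At most two inverse multipliers are composed in solving \eqref{system}, and \eqref{inv} follows from \eqref{alg}.
\end{proof}

\section{Inversion of the operator}\label{s4}

\begin{proof}[Proof of Theorem \ref{A}]
Put $d_*=4d+8$ and $C=3d_*$. Choose $b$ with $Cb<\sigma$ and seminorms $N_j\le b|\cdot|$ as in Definition \ref{defB}. Take $s_1>s+Cb$ and $j_0$ large. We make two Newton steps for each integer. So put $N_{j+1/2}=(N_j+N_{j+1})/2$, and let $j$ run over $j_0+\frac12\mathbb N$. Then $N_j-N_{j+1/2}\ge2^j/3$ on $S_j$. Set
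\[
h_j=s+2^{-j}+CN_j,\qquad \delta_j=2^{-j}/10 .
\]
Thus $h_{j+1/2}\le h_j-2\delta_j$, and the two sides differ by at least $d_*2^j$ on $S_j$.

Let $x_{j_0}=x^0$, $x_{j+1/2}=x_j-\A_j(x_j)^{-1}\phi(x_j)$ and $\eps_j=|\phi(x_j)|_{h_j}$. By \eqref{inv}, the increment has norm at most $e^{(d+1)2^j}\eps_j$ for the weight $h_j-\delta_j$. By \eqref{taylor} and \eqref{err},
\begin{equation}\label{rec}
\eps_{j+1/2}\le e^{(2d+3)2^j}\big(\eps_j+e^{-d_*2^j}\big)\eps_j .
\end{equation}
If $\eps_j\le e^{-d_*2^j}$, the right side is at most $e^{-\frac32d_*2^j}\le e^{-d_*2^{j+1/2}}$. The initial bound holds for $Q$ close to $P^0$. The increments are then so small that \eqref{ball} holds at every step. Hence $x_j$ converges for $|\cdot|_s$ to a zero of $\phi$. The convergence is uniform in $Q$, so the limit is holomorphic in $Q$, and it is real for real $Q$.

For uniqueness, choose $b$ and $s_0>0$ with $s_0+Cb<s$. Use the same weights with $s_0$ in place of $s$, and with $s_1<s$. Two normal forms near $(\id,0)$ give zeros $x$ and $x+\dot x$ near $x^0$, since the equation determines $p$ from $(G,\lambda)$. We have
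\[
\A_j\dot x=(\A_j-\phi'(x))\dot x-\big(\phi(x+\dot x)-\phi(x)-\phi'(x)\dot x\big).
\]
Estimate the right side for the weight $h_{j+1/2}+\delta_j$ and apply \eqref{inv}. The numbers $|\dot x|_{h_j}$ satisfy \eqref{rec}, so they tend to $0$, and $\dot x=0$.
\end{proof}

\section{Exposed tubes}\label{s5}

From now on $m=0$. We shall build maps $F=H\circ R\circ H^{-1}$ that stay close to $R$ on a fixed strip $U$, while the tube on which $H$ is controlled shrinks. The property that we propagate is that the image of this tube sticks out of $U$ in every normal direction. It allows us to adjust all the resonant Fourier coefficients, in the coordinates given by $H$, by a correction of $F$ which is small on $U$.

\subsection{Setting}
In Sections \ref{s5} and \ref{s6} we assume that
\begin{equation}\label{expo}
L(k)\le C_\alpha|k|\qquad(k\ne0).
\end{equation}
We use the variable $z=i\theta=y+ix$, so that $R(z)=z+i\omega$ and the real torus is $i\R^n$. Maps commute with the translations of $2\pi i\Z^n$. A map or function $f$ is \emph{real} if it equals $f^*(z)=-\overline{f(-\bar z)}$. The dot product is complex bilinear, and $Z^2=Z\cdot Z$.

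Fix $\rho>0$. Let $\Ball\subset\R^n$ be the closed ball of radius $\rho$, and let $U=\{|\Re z|<\rho/2\}$. A \emph{body} is a compact convex set $D=-D\subset2\Ball$. We write $h_D$ for its support function, $T(D)=D+i\R^n$, and $D_t=(1+t)D$. For periodic $f=\sum f_ke^{k\cdot z}$, put
\[
\|f\|_D=\sup_{T(D)}|f|,\qquad |f|_D=\sum|f_k|e^{h_D(k)}.
\]
Let $\E(H,D)$ be the set of uniform limits on $U\cup H(T(D))$ of real entire maps, or of real entire periodic functions.

\emph{Convention.} The letter $c$ denotes large exponents that depend only on $n$ and may change from line to line. The parameter $M$ always exceeds a threshold depending on $n,\rho,C_\alpha$, so that multiplicative constants are absorbed in $M^c$.

Let $H$ be a $C^2$ local diffeomorphism near $T(D)$, not necessarily holomorphic. For $w\in T(D)$ and $\xi\in\R^n$ put
\[
\psi_{w,\xi}(Z)=\xi\cdot DH(w)^{-1}(Z-H(w))+(Z-H(w))^2 .
\]
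If $H$ is holomorphic, this is a polynomial in $Z$.

\begin{defn}
The pair $(w,\xi)$ is an \emph{$M$-peak} if $M^{-1}\le|\xi|\le M$ and
\[
\Re\psi_{w,\xi}(H(z))\le-|z-w|^2/M\ \text{ on }T(D),\qquad \Re\psi_{w,\xi}\le-1/M\ \text{ on }U.
\]
The pair $(H,D)$ is \emph{$M$-exposed} if
\begin{itemize}
\item $D$ contains the ball of radius $1/M$;
\item on $T(D)$, $\|H-\id\|_{C^2}\le M$ and $|DH^{-1}|\le M$;
\item for every $y\in\partial D$ and every ray of outer normals to $D$ at $y$, there is an $M$-peak with $\Re w=y$ and $\xi$ in that ray.
\end{itemize}
It is \emph{$M$-regular} if moreover $H$ is real and holomorphic on $T(D_{1/M})$, with $|H-\id|\le M$ there.
\end{defn}

For example, $(\id,\Ball)$ is $M$-regular. Indeed, with $w=y$ and $\xi=4y$ one has $\Re\psi_{w,\xi}(z)\le-|z-w|^2$ on $T(\Ball)$.

\begin{lemma}[Stability]\label{stab}
Let $(H,D)$ be $M$-exposed.
\begin{enumerate}
\item[(i)] If $\|\tilde H-H\|_{C^2}\le M^{-c}$ on $T(D)$, then $(\tilde H,D)$ is $2M$-exposed, and the $M$-peaks of $H$ are $2M$-peaks of $\tilde H$.
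\item[(ii)] Suppose that $\|H-\id\|_{C^3}\le M$, or that $(H,D)$ is $M$-regular. If $(w,\xi)$ is an $M$-peak, then $(w+ix,\xi)$ is a $2M$-peak for $|x|\le M^{-c}$.
\item[(iii)] If $(H,D)$ is $M$-regular, then $(H,D_t)$ is $4M$-exposed for $0\le t\le M^{-c}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\psi_{w,\xi}(H(w+\zeta))=\xi\cdot\zeta+q(w,\zeta)$, where
\begin{equation}\label{q}
q=\xi\cdot DH(w)^{-1}\big(H(w+\zeta)-H(w)-DH(w)\zeta\big)+\big(H(w+\zeta)-H(w)\big)^2 .
\end{equation}
Since $T(D)$ is convex, a change of $H$ of $C^2$-size $\eta$ changes $q$ by at most $M^c\eta|\zeta|^2$. It changes $\psi_{w,\xi}(Z)$ by at most $M^c\eta(1+|Z-H(w)|)$, whereas
\begin{equation}\label{onU}
\Re\psi_{w,\xi}(Z)\le\min\big(-1/M,\ M^c-\tfrac12|Z-H(w)|^2\big)\qquad(Z\in U).
\end{equation}
This proves (i). For (ii), apply (i) to $H(\cdot+ix)$. For (iii), apply (i) to the map $y+ix\mapsto H((1+t)y+ix)$, and divide $\xi$ by $1+t$.
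\end{proof}

\subsection{A difference equation without small divisors}

\begin{lemma}\label{control}
Let $(H,D)$ be $M$-exposed, with $H$ real and holomorphic near $T(D)$. Suppose that $\|H-\id\|_{C^{n+4}}\le M$ on $T(D)$ and $|DH-I|\le1/3$ on $i\R^n$. For every real $\C^n$-valued $e$ with $|e|_D<\infty$, there are a real $X$ and $f\in\E(H,D)$ such that
\begin{gather*}
(DH\circ R)\,(X\circ R-X)=e+f\circ H,\\
|X|_D+|f\circ H|_D+\sup_U|f|\le\exp(M^c)|e|_D .
\end{gather*}
\end{lemma}

\begin{proof}
Let $J=(DH\circ R)^{-1}$ and $h=h_D$. For $k=0$ and for $|k|\ge M^c$, we construct an entire periodic scalar function $\Psi_k$ such that the Fourier coefficients of $W_k=(\Psi_k\circ H)J$ satisfy
\begin{equation}\label{packet}
\sup_U|\Psi_k|\le M^c,\qquad e^{h(l)}|\widehat W_k(l)|\le\frac{M^c}{(1+|k-l|)^{n+1}},\qquad |Y_k^{-1}|\le M^c,
\end{equation}
where $Y_k=e^{h(k)}\widehat W_k(k)$. We always compute the coefficient of index $l$ on a torus $\Re z=y_l\in D$ with $l\cdot y_l=h(l)$.

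For $k=0$ take $\Psi_0=1$. The derivatives of $J$ up to order $n+1$ are bounded by $M^c$, and $|J-I|\le1/2$ on $i\R^n$. This gives \eqref{packet}.

For large $k$, take an $M$-peak with $\Re w=y_k$ and $k=t\xi$, $t>0$. Let $\chi\ge0$ be a standard bump function of integral $1$ supported in $|x|\le\eta$. The radius $\eta$ is a negative power of $M$, to be chosen, and small enough for Lemma \ref{stab}(ii). Put
\[
\Psi_k(Z)=t^{n/2}\sum_{p\in\Z^n}\int\chi(x)\,e^{ik\cdot x}\exp\big(t\,\psi_{w+ix,\xi}(Z+2\pi ip)\big)\,dx .
\]
The sum has Gaussian decay, so $\Psi_k$ is entire. By \eqref{onU}, $|\Psi_k|\le M^ct^{n/2}e^{-t/2M}\le M^c$ on $U$.

Unfold the sum over $p$ and write $z=w+ix+\zeta$, with $\Re\zeta=y_l-y_k$. Then
\[
\widehat W_k(l)=\frac{t^{n/2}}{(2\pi)^n}\int_{\R^n}e^{-l\cdot(w+\zeta)}\int\chi(x)e^{i(k-l)\cdot x}J(z)\,e^{t\xi\cdot\zeta+tq(w+ix,\zeta)}\,dx\,d\Im\zeta .
\]
The first exponential has modulus $e^{-h(l)}$. The last has modulus at most $e^{-t|\zeta|^2/2M}$. By \eqref{q}, the $x$-derivatives of $q$ of order at most $n+1$ are bounded by $M^c|\zeta|^2$. After $n+1$ integrations by parts, the inner integral is therefore at most
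\[
M^c(1+|k-l|)^{-n-1}(1+t|\zeta|^2)^{n+1}e^{-t|\zeta|^2/2M}.
\]
Integration in $\Im\zeta$ gives the second bound in \eqref{packet}.

For $l=k$, substitute $\zeta=iv/\sqrt t$. The terms linear in $\zeta$ cancel, and
\[
tq(w+ix,\zeta)=-\mathcal Q(v)+O\big(M^c(\eta|v|^2+t^{-1/2}|v|^3)\big),
\]
where $\mathcal Q$ is a complex quadratic form with $|\mathcal Q(v)|\le M^c|v|^2$. Both $tq$ and $-\mathcal Q$ have real part at most $-|v|^2/2M$. Hence
\[
(2\pi)^ne^{k\cdot w}\,\widehat W_k(k)=J(w)\int e^{-\mathcal Q(v)}dv+O\big(M^c(\eta+t^{-1/2})\big),
\]
with $c$ independent of the choice of $\eta$. The Gaussian integral has modulus $\pi^{n/2}|\det\mathcal Q|^{-1/2}\ge M^{-c}$. Choosing $\eta$ and $1/|k|$ below suitable negative powers of $M$ completes \eqref{packet}.

Now let $\Delta$ be a large power of $M$, and let
\[
\mathcal R=\{k\in\Z^n:|e^{ik\cdot\omega}-1|<\tfrac12e^{-C_\alpha\Delta}\}.
\]
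This set contains $0$. By \eqref{expo}, its elements are more than $\Delta$ apart. For $(b_k)\in\ell^1(\mathcal R,\C^n)$ put $f=\sum\Psi_kY_k^{-1}b_k$. Consider the operator on $\ell^1$ which sends $(b_k)$ to the coefficients of $J\cdot f\circ H$ of indices $l\in\mathcal R$, multiplied by $e^{h(l)}$. By \eqref{packet}, it is within $M^c/\Delta\le1/2$ of the identity.

So we can choose $(b_k)$, of norm at most $M^c|e|_D$, such that $J(e+f\circ H)$ has no modes in $\mathcal R$. We obtain $X$ by dividing the other modes by $e^{ik\cdot\omega}-1$. Finally we replace $(X,f)$ by its average with $(X^*,f^*)$.
\end{proof}

\subsection{Realizing a prescribed dynamics}

\begin{lemma}\label{iter}
There is $c_1=c_1(n)$ with the following property. Let $(H,D)$ be $M$-regular, with $|DH-I|\le1/4$ on $i\R^n$. Let
\[
0<\mu\le M^{-c_1},\qquad 0<\eps\le\mu^{c_1}\exp(-M^{c_1}).
\]
Let $F\in\E(H,D_\mu)$, and let $F_0$ be real and holomorphic on $T(D_\mu)$, with
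\[
\|F_0-R\|_{D_\mu}\le\eps,\qquad\|F\circ H-H\circ F_0\|_{D_\mu}\le\eps .
\]
Then there are a real holomorphic $\tilde H$ on $T(D_{2\mu/3})$ and $\tilde F\in\E(\tilde H,D_{\mu/2})$ with
\begin{gather*}
\|\tilde H-H\|_{D_{\mu/2}}+\sup_U|\tilde F-F|\le\sqrt\eps,\\
\|\tilde F\circ\tilde H-\tilde H\circ F_0\|_{D_{\mu/2}}\le\exp(-\eps^{-1/c_1}).
\end{gather*}
If $F_0=R$, the last error can be made zero.
\end{lemma}

\begin{proof}
Start from $(F,H)$ and $t=\mu$. Suppose that the current pair $(F_j,H_j)$ has error $e=F_j\circ H_j-H_j\circ F_0$ with $\|e\|_{D_t}=\eps_j\le\eps$, and that $H_j$ is $\sqrt\eps$-close to $H$ in $C^{n+4}(T(D_t))$. For small $\delta$ we have $|e|_{D_{t-\delta}}\le(M/\delta)^c\eps_j$. By Lemma \ref{stab}, Lemma \ref{control} applies to $(H_j,D_{t-\delta})$ with a fixed power of $M$. Put
\[
F_{j+1}=F_j+f,\qquad H_{j+1}=H_j\circ(\id+X).
\]
The new error is
\[
H_j\circ F_0\circ(\id+X)-H_j\circ(F_0+X\circ F_0)+(e+f\circ H_j)\circ(\id+X).
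\]
Its principal part, $(DH_j\circ R)(X-X\circ R)+e+f\circ H_j$, vanishes. On $T(D_{t-3\delta})$, Taylor's formula and Cauchy's inequality give
\[
\eps_{j+1}\le K\delta^{-c}\big(\eps_j+\|F_0-R\|_{D_\mu}\big)\eps_j,\qquad K=\exp(M^c).
\]
The increment of $H_j$ in $C^{n+4}$, and that of $F_j$, are at most $K\delta^{-c}\eps_j$.

Take $\delta=\eps^{1/(8c)}$. If $c_1$ is large, then $K\delta^{-c}\le\eps^{-1/4}$ and $\mu\ge\sqrt\delta$. We can make $\lfloor\mu/(10\delta)\rfloor\ge\eps^{-1/c_1}$ steps, each of which divides the error by at least $3$. The increments add up to $O(\eps^{3/4})$, which justifies the induction.

If $F_0=R$, use $2^{-j}\delta$ at step $j$. Then $\eps_{j+1}\le\eps^{-1/4}2^{cj}\eps_j^2$, and the infinite iteration converges. The set $\tilde H(T(D_{\mu/2}))$ lies in the image of every tube used, so the corrections $f$ are summable on it.
\end{proof}

\section{Cutting the domain of linearization}\label{s6}

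Fix a unit vector $\nu\in\R^n$, and let $y^\perp$ be the projection of $y$ on $\nu^\perp$. We call $(F,H,D)$ an \emph{$M$-triple} if $\Ball\cap\nu^\perp\subset D\subset\Ball$, the pair $(H,D)$ is $M$-regular, $F\in\E(H,D_{1/M})$, and $F\circ H=H\circ R$. Its \emph{height} is $a=h_D(\nu)\in[1/M,\rho]$. Let $\tau_k\in(-\pi,\pi]$ represent $k\cdot\omega$ modulo $2\pi$.

\begin{prop}\label{step}
There are $N,c_0\ge3$, depending only on $n$, with the following property. Let $(F,H,D)$ be an $M$-triple of height $a$, with $|DH-I|\le1/5$ on $i\R^n$, and let $\gamma\ge M^{c_0}$. Let $\Sigma\subset\Z^n$ be non-empty, and suppose that for all $k,k'\in\Sigma$
\begin{gather}
\Big|\frac k{|k|}-\nu\Big|\le\frac a{100\rho},\qquad\frac{20N\gamma}a\le|k|\le\gamma^3,\label{h1}\\
|\tau_k|\le e^{-3N\gamma},\qquad 0<\tau_k/\tau_{k'}\le e^\gamma .\label{h2}
\end{gather}
Then there is an $e^{c_0\gamma}$-triple $(F',H',D')$ with $\frac34D\subset D'\subset D$ and
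\[
h_{D'}(k)\le h_D(k)-\gamma/2\quad(k\in\Sigma),\qquad \sup_U|F'-F|+\|H'-H\|_{D/2}\le e^{-\gamma}.
\]
\end{prop}

Put $\Gamma=e^\gamma$ and $\eps=\Gamma^{-N}$. In the proof, the exponents $c$ do not depend on $N$, which is chosen last.

\subsection{The resonant group}
Choose a basis $(k_i)$ of the span of $\Sigma$ inside $\Sigma$. By Cramer's rule there is $\tau\in\R^n$ with $k_i\cdot\tau=\tau_{k_i}$ and $|\tau|\le\gamma^c\max|\tau_k|$. Any $k\in\Sigma$ satisfies a relation $m_0k=\sum m_ik_i$, with integers bounded by $\gamma^c$ and $m_0\ne0$. The number $m_0\tau_k-\sum m_i\tau_{k_i}$ is small and lies in $2\pi\Z$, so it vanishes. Thus $k\cdot\tau=\tau_k$ for all $k\in\Sigma$. By \eqref{h2} we can write
\[
\tau=t_0v,\qquad|t_0|\le\eps^3,\qquad|v|\le\Gamma^2,\qquad1\le k\cdot v\le\Gamma\quad(k\in\Sigma).
\]

The closed group $\Sigma^\circ=\{x\in\R^n:k\cdot x\in2\pi\Z\ \ \forall k\in\Sigma\}$ contains $\omega-\tau$. If a character $l\ne0$ of $\T^n$ is trivial on $\Sigma^\circ$, then $e^{-C_\alpha|l|}\le|l||\tau|\le|l|e^{-\gamma}$, so $|l|\ge\gamma/(C_\alpha+1)$. Take a bump function of mean $1$ on $\T^n$, supported in any ball of radius $\eta$. By its Fourier expansion, its Haar average over $\Sigma^\circ/2\pi\Z^n$ is $1+O(\eta^{-n-1}/\gamma)$. For $c_0$ large, $\Sigma^\circ$ therefore meets every ball of the radius $M^{-c}$ of Lemma \ref{stab}(ii).

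\subsection{A model with positive coefficients}
Let
\[
g(z)=\Gamma^2\sum_{k\in\Sigma}e^{k\cdot z-h_D(k)} .
\]
We linearize the vector field $v+g\nu$ by a map $G^+=\id+u\nu$. The equation is
\begin{equation}\label{model}
\partial_vu=g(z+u\nu).
\end{equation}
Let $u_0=0$ and $u_{j+1}=\partial_v^{-1}g(z+u_j\nu)$. The modes $l$ which occur are sums of elements of $\Sigma$. They satisfy $l\cdot\nu>0$, $l\cdot v\ge1$ and $|l|\le\gamma^3\,l\cdot v$. So the $u_j$ are entire, and their coefficients are non-negative and increase with $j$. Let $u=\sum\hat u(l)e^{l\cdot z}$ be the limit series, and let $\mathcal O=\{y\in\R^n:u(y)<\infty\}$. The function $u$ is convex on $\mathcal O$, and $|u(z)|\le u(\Re z)$. Moreover
\begin{equation}\label{first}
\hat u(k)\ge\Gamma e^{-h_D(k)}\qquad(k\in\Sigma).
\end{equation}

Let $\mathcal Z=\{|y^\perp|\le3\rho,\ \nu\cdot y\le3a/4\}$. By \eqref{h1}, $h_{\mathcal Z}(k)-h_D(k)\le-a|k|/5\le-4N\gamma$ on $\Sigma$. So $|g|_{\mathcal Z}\le\eps^3$, and induction on $j$ gives
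\begin{equation}\label{small}
|u|_{\mathcal Z}\le2\eps^3 .
\end{equation}

On $\R^n$, positivity gives $|\nabla u_j|\le\gamma^3\partial_vu_j\le\gamma^3g(y+u_j\nu)$. Also, $g$ changes at most by a factor $e$ over a distance $\gamma^{-3}$. Let $y_0\in\mathcal O$ and $g(G^+(y_0))\le K$, with $K\ge1$. A continuity argument along segments, applied to each $u_j$, shows that
\begin{equation}\label{margin}
u(y)\le u(y_0)+\tfrac12\gamma^{-3}\qquad\text{for }|y-y_0|\le(6\gamma^6K)^{-1}.
\end{equation}
Hence $\mathcal O$ is open, and \eqref{model} holds on $T(\mathcal O)$. On each line parallel to $\nu$ which meets $\mathcal O$, the map $G^+$ is increasing. Its image is the whole line: if $u$ stayed bounded up to a finite endpoint, that endpoint would lie in $\mathcal O$.

The map $G^+$ is injective on $T(\mathcal O)$. Indeed, $t\mapsto G^+(z+tv)$, $t\le0$, is an integral curve of $v+g\nu$, and $u(z+tv)\to0$ as $t\to-\infty$. Differentiating \eqref{model} along $\nu$, we also find
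\[
\det DG^+(z)=1+\partial_\nu u(z)=\exp\int_{-\infty}^0(\partial_\nu g)\big(G^+(z+tv)\big)\,dt .
\]
By positivity, it follows that
\begin{equation}\label{det}
|\det DG^+(z)|\ge1/\det DG^+(\Re z).
\end{equation}

\subsection{The new body}
Since $\Ball\cap\nu^\perp\subset D\subset\Ball$, the upper half of $D$ has the form
\[
D^+=\{y:\ y^\perp\in\Ball,\ 0\le\nu\cdot y\le b(y^\perp)\},
\]
with $b$ concave. Fix a smooth convex function $\Xi_1$ with $\Xi_1(t)=0$ for $t\le1$ and $\Xi_1(t)=t-2$ for $t\ge3$. Let $\Xi(t)=\eps\,\Xi_1(t/\eps)$, and put
\[
D'^+=\{y\in D^+\cap\mathcal O:\ \nu\cdot y+\Xi(u(y))\le b(y^\perp)\},\qquad D'=D'^+\cup(-D'^+).
\]
By \eqref{small}, $D'$ coincides with $D$ in the slab $|\nu\cdot y|\le3a/4$. It is cut out of $D$ by one convex inequality and its mirror image. So it is a body, and it contains $\frac34D$ and $\Ball\cap\nu^\perp$. On $D'$ we have $u\le\rho+1$. Hence \eqref{first} gives $h_{D'}(k)\le h_D(k)-\gamma/2$ on $\Sigma$.

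For $y\in D'^+$, the point $G^+(y)$ is within $2\eps$ of $D$, so $g(G^+(y))\le\Gamma^3$. By \eqref{margin}, $u\le\rho+2$ on the $\Gamma^{-4}$-neighborhood of $D'^+$. Over the $\Gamma^{-5}$-neighborhood, the derivatives of $G^+$ up to order $3$ are thus at most $\Gamma^c$. So is $|(DG^+)^{-1}|$, by \eqref{det}.

By the inverse function theorem, $G^+$ is $\Gamma^c$-bi-Lipschitz on a ball around each $w\in T(D'^+)$, whose image contains the ball of radius $\Gamma^{-c}$ around $G^+(w)$. As $G^+$ is injective and $u$ is bounded,
\begin{equation}\label{lip}
|G^+(z)-G^+(w)|\ge\Gamma^{-c}|z-w|\qquad\text{for }z,w\in T(D'^+).
\end{equation}

\subsection{The new peaks}
We compare $G^+$ with a smooth map which respects the tubes exactly. On $T(D'^+)$ put
\[
\tilde G(z)=z+u(z)\,\frac{\Xi(u(y))}{u(y)}\,\nu,\qquad y=\Re z .
\]
This is the identity over the slab. We extend it to $T(D')$ by $\tilde G=\tilde G^*$. Above the slab, the displacement is parallel to $\nu$ and has modulus at most $b(y^\perp)-\nu\cdot y\le a/4$. Hence $\tilde G(T(D'))\subset T(D)$. On real vectors, $\tilde G$ is a diffeomorphism of $D'$ onto $D$.

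Split the series of $u$ at $|l|=\Gamma^6$. The bound on the $\Gamma^{-4}$-neighborhood controls the tail, so $|D^ju(z)|\le\Gamma^c(u(y)+\eps)$ for $j\le2$. The $j$-th derivative of $\Xi(t)/t-1$ is $O(\eps(t+\eps)^{-j-1})$. Therefore
\begin{equation}\label{close}
\|\tilde G-G^+\|_{C^2}\le\Gamma^c\eps\qquad\text{on }T(D'^+).
\end{equation}
For $N$ large, $\tilde G$ thus satisfies \eqref{lip} on each half of $T(D')$, and $|D\tilde G^{-1}|\le\Gamma^c$. Two points in different halves either both lie over the slab, or have images at distance at least $a/2$. So $\tilde G$ satisfies \eqref{lip} on all of $T(D')$.

\emph{We claim that $(H\circ\tilde G,D')$ is $\Gamma^c$-exposed.} Take $y\in\partial D'$ and a ray of outer normals at $y$. Let $Y$ be the differential of $\tilde G|_{\R^n}$ at $y$. The ray is the image under the transpose $Y^{\mathsf T}$ of a ray of outer normals to $D$ at $\tilde G(y)$. By Lemma \ref{stab}(ii) and the density of $\Sigma^\circ$, the map $H$ has a $2M$-peak $(w,\xi)$ with $\xi$ in the latter ray and
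\[
w=\tilde G(y)+ix,\qquad x\in\Sigma^\circ .
\]
Put $w'=y+ix$ and $\xi'=Y^{\mathsf T}\xi$. The series $u$ has real coefficients and is invariant under $i\Sigma^\circ$. Hence $\tilde G(w')=w$ and $\Re(D\tilde G(w')\zeta)=Y\Re\zeta$. It follows that the function $\Re\psi_{w',\xi'}$ of $H\circ\tilde G$ is equal to the function $\Re\psi_{w,\xi}$ of $H$. It is at most $-1/2M$ on $U$. For $z\in T(D')$, its value at $H(\tilde G(z))$ is at most
\[
-|\tilde G(z)-\tilde G(w')|^2/2M\le-\Gamma^{-c}|z-w'|^2 .
\]
This proves the claim.

\subsection{A real model}
Let $\mu=1/\Gamma$; then $|g|\le\Gamma^3$ on $T(D_{3\mu})$. Let $F^+$ be the flow of $v+g\nu$ at time $it_0$, followed by the translation by $i(\omega-\tau)$. On $T(D_{2\mu})$ we have $|F^+-R|\le\Gamma^3\eps^3$. By \eqref{model}, and since $\omega-\tau\in\Sigma^\circ$, we have $F^+\circ G^+=G^+\circ R$. We now glue this pair to its mirror image.

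Let $\mathcal Z'=\{|y^\perp|\le2\rho,\ |\nu\cdot y|\le a/2\}$, and let $\Pi$ be the projection on the modes with $l\cdot\nu>0$. Consider the equation
\[
\chi=-\Pi(u\circ\Phi)-\big(\Pi(u\circ\Phi)\big)^*,\qquad\Phi=\id+\chi\nu .
\]
By \eqref{small} and \eqref{alg}, the right side preserves the ball $|\chi|_{\mathcal Z'}\le4\eps^3$, with Lipschitz constant $O(\eps^3/a)$. So there is a solution, and it is real. The function $\chi+u\circ\Phi$ has only modes with $l\cdot\nu\le0$. Hence $\Theta=G^+\circ\Phi$ extends holomorphically over $\{|y^\perp|\le2\rho,\ \nu\cdot y\ge-a/2\}$, with $|\Theta-\id|\le6\eps^3$.

For $\nu\cdot y>-a/4$ put
\[
G=\Theta^{-1}\circ G^+,\qquad F_0=\Theta^{-1}\circ F^+\circ\Theta .
\]
For $|\nu\cdot y|<a/4$ these maps equal $\Phi^{-1}$ and $\Phi^{-1}\circ R\circ\Phi$, which are real. So they extend by symmetry to real holomorphic maps. The map $F_0$ is defined on $T(D_\mu)$, with $\|F_0-R\|_{D_\mu}\le\eps^2$. The map $G$ is defined on $T(D'_{\Gamma^{-c}})$. By \eqref{close}, it is $\Gamma^c\eps$-close to $\tilde G$ in $C^2(T(D'))$. For $c$ and then $N$ large, it therefore takes values in $T(D_{\mu/4})$. Finally,
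\[
F_0\circ G=G\circ R,\qquad\|G-\id\|_{D/2}\le\eps^2 .
\]

\subsection{End of the proof of Proposition \ref{step}}
Since $F\circ H=H\circ R$, we have $\|F\circ H-H\circ F_0\|_{D_\mu}\le\eps$. If $N>c_1$ and $c_0\ge c_1$, Lemma \ref{iter} gives a pair $(\tilde F,\tilde H)$. Put $H_1=\tilde H\circ G$. Then
\[
|\tilde F\circ H_1-H_1\circ R|=|(\tilde F\circ\tilde H-\tilde H\circ F_0)\circ G|\le\exp(-\Gamma^{N/c_1}).
\]
On $T(D')$, the map $H_1$ is $\Gamma^c\sqrt\eps$-close to $H\circ\tilde G$ in $C^2$. By the claim and Lemma \ref{stab}(i), for $N$ large $(H_1,D')$ is $M_1$-regular, where $M_1=\Gamma^{c_2}$ and \emph{$c_2$ does not depend on $N$}. Also $|DH_1-I|\le1/4$ on $i\R^n$.

Take in addition $N>c_1^2c_2$. The error above is then small enough for a second application of Lemma \ref{iter}, to $(\tilde F,H_1,D')$, with the parameters $M_1$ and $M_1^{-c_1}$ and with $F_0=R$. It gives $F'\circ H'=H'\circ R$. By Lemma \ref{stab}(i), $(F',H',D')$ is a $\Gamma^{c_0}$-triple if $c_0>c_1c_2$. Both $\sup_U|F'-F|$ and $\|H'-H\|_{D/2}$ are $O(\sqrt\eps)$, which gives the last assertion.\qed

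\section{Optimality of the arithmetic condition}\label{s7}

For $E\subset\Z^n\setminus\{0\}$, define $\B(E)$ as in Definition \ref{defB}, with $S_j\cap E$ in place of $S_j$. By Lemma \ref{basic}(i), $\B$ is subadditive, and only large vectors with $|k|\le L(k)^2$ contribute to it.

\subsection{Sparse families of resonances}

\begin{lemma}\label{sparse}
Let $0<\kappa<1$. Up to a finite set, any subset of $\{k:|k|\le L(k)^2\}$ is a union of at most $8n$ sets of the following kind, called \emph{$\kappa$-sparse}. The set is a union of non-empty blocks $\Sigma_i$, the sign of $\tau_k$ is constant on it, and there are numbers $L_i$ with
\[
L_i\le L(k)\le(1+\kappa/2)L_i\quad(k\in\Sigma_i),\qquad L_{i+1}\ge\exp(L_i^2).
\]
\end{lemma}

\begin{proof}
Sort the vectors into finite blocks according to the consecutive powers of $1+\kappa/2$ between which $L(k)$ lies. Call the lower power the level of the block. For large $L$, at most $2n$ non-empty blocks have level in $[L,e^{\sqrt L}]$.

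Indeed, otherwise we could take $k_0,\dots,k_n$ in alternate blocks. Then $|k_i|\le4e^{2\sqrt L}$ and $L(k_{i+1})-L(k_i)\ge\kappa L/2$. There is a non-trivial integer relation $\sum m_ik_i=0$ with $|m_i|\le e^{c\sqrt L}$. Since $e^{-L(k)}\le|\tau_k|\le2e^{-L(k)}$, the sum $\sum m_i\tau_{k_i}$ is small and dominated by its first non-zero term. But it lies in $2\pi\Z$, a contradiction.

So the $4n$-th non-empty block after a block of large level $L$ has level at least $\exp(e^{\sqrt L/2})\ge\exp(L^2)$. It remains to split according to the rank of the block modulo $4n$ and to the sign of $\tau_k$.
\end{proof}

We shall apply Proposition \ref{step} repeatedly, starting from $(R,\id,\Ball)$. The first $\gamma$ will be as large as we wish, and $\gamma$ will increase by at least $1$ at each step. A step changes $F$ by at most $e^{-\gamma}$ on $U$. It changes $H$ by at most $e^{-\gamma}$ on a strip of width $1/2M\ge1/2\gamma$. Therefore $F$ stays as close to $R$ on $U$ as we wish, and the bound $|DH-I|\le1/5$ persists. If there are infinitely many steps, the maps $H$ converge in $C^\infty$ on the real torus.

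\begin{lemma}\label{epoch}
Assume \eqref{expo}, and let $a_*>0$ and $0<\kappa\le1/(4N)$. Let $E$ be $\kappa$-sparse, with $\B(E)>8\rho/\kappa$. Suppose that all but finitely many $k\in E$ satisfy
\[
\big|k/|k|-\nu\big|\le a_*/(100\rho),\qquad20N\kappa L(k)\le a_*|k|.
\]
Then, from any triple obtained as above, finitely many further steps lead to a triple of height less than $a_*$.
\end{lemma}

\begin{proof}
The set $E$ is infinite. Use its blocks $\Sigma_i$ in order, from a late one onwards, with $\gamma_i=\kappa L_i$. As long as the height is at least $a_*$, conditions \eqref{h1} and \eqref{h2} hold. Also $\gamma_{i+1}\ge(e^{c_0\gamma_i})^{c_0}$, so the process can continue.

Suppose that it never stops, and let $D^i$ be the successive bodies. The seminorms $2h_{D^i}/\kappa\le(2\rho/\kappa)|\cdot|$ decrease, by at least $L_i$ on $\Sigma_i$. Moreover $|k|\ge L_i/C_\alpha\ge4L_{i-1}^2$ on $\Sigma_i$. Lemma \ref{crit} gives $\B(E)\le8\rho/\kappa$, a contradiction.
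\end{proof}

\subsection{Proofs of the converse theorems}

\begin{lemma}\label{uniq}
Let $F=H\circ R\circ H^{-1}$ on $\T^n$, with $H$ of class $C^1$ and $|DH-I|\le1/4$. Every solution $\varphi$ of \eqref{arnold} has the form $H(\cdot+\theta_0)$.
\end{lemma}

\begin{proof}
Lift \eqref{arnold} to $\R^n$ and put $\Phi=H^{-1}\circ\varphi$. Then $\Phi\circ R=H^{-1}(H\circ R\circ\Phi-\beta)$, so
\[
|\Phi\circ R-\Phi-\omega+\beta|\le|\beta|/3 .
\]
Averaging gives $\beta=0$. The continuous function $\Phi-\id$ is then invariant under $R$, hence constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Assume \eqref{expo} first. Take $\rho=2s$, so that $U$ is the strip $\T^n_s$. By subadditivity and compactness of the sphere, there is a direction $\nu$ such that $\B$ is infinite on every cone around $\nu$. Given $a_*>0$, take
\[
\kappa=\min\big(1/(4N),\ a_*/(20NC_\alpha)\big).
\]
By Lemma \ref{sparse}, some $\kappa$-sparse set satisfies the hypotheses of Lemma \ref{epoch}. Apply that lemma successively with $a_*=\rho/2,\rho/4,\dots$. We obtain $M_i$-triples $(F_i,H_i,D^i)$ whose heights tend to $0$, the $i$-th step having parameter $\gamma_i\ge M_i^3$. The limits satisfy $\|F-R\|_s<\eps$ and $F=H\circ R\circ H^{-1}$, with $H$ smooth. By Lemma \ref{uniq}, it suffices to show that $H$ is not analytic.

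Let $y_i\to0$ be the point of $\partial D^i$ on the ray $\R_+\nu$, and take a peak $(w_i,\xi_i)$ with $\Re w_i=y_i$. The function $\psi_{w_i,\xi_i}$ vanishes at $H_i(w_i)$, so this point is not in $U$:
\begin{equation}\label{out}
|\Re H_i(w_i)|\ge s .
\end{equation}
Suppose that $H$ extends holomorphically to a strip. For large $i$, we have $|H-H_i|\le2e^{-\gamma_i}$ on $\Re z=0$, and $|H-H_i|\le2M_i$ on $\Re z=(1+1/M_i)y_i$. The three lines theorem gives
\[
|H(w_i)-H_i(w_i)|\le2M_ie^{-\gamma_i/(M_i+1)}\to0 .
\]
But $\Re H(w_i)\to0$, because $H$ is real and $y_i\to0$. This contradicts \eqref{out}.

If \eqref{expo} fails, a direct construction works, in the variable $\theta$. Let $H_0=\id$ and $H_{i+1}=H_i\circ G_i$, where
\[
G_i(\theta)=\theta+e^{-\sqrt{|k|}}\sin(k\cdot\theta)\,v,\qquad v\perp k,\quad|v|=1,
\]
and $k=k_i$. These maps and their inverses are entire. On $\T^n_t$ we have $|G_i\circ R\circ G_i^{-1}-R|\le e^{t|k|-L(k)}$. Choose $k_i$ inductively, with $|k_i|$ and $L(k_i)/|k_i|$ very large. Then $H_i\circ R\circ H_i^{-1}$ converges on $\T^n_s$ to a map $\eps$-close to $R$. Also $H_i$ converges in $C^\infty$ to some $H$ with $|DH-I|\le1/4$. Since $[DH_i]=I$, the Fourier coefficient of $H-\id$ at $k_i$ has norm $(\frac12+o(1))e^{-\sqrt{|k_i|}}$. So $H$ is not analytic, and Lemma \ref{uniq} concludes the proof.
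\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Here $L(k)=o(|k|)$ by Lemma \ref{basic}(ii). Take $\rho=2s$, $a_*=\vartheta s$ and $\kappa=1/(4N)$. Cover the unit sphere by caps of radius $\vartheta/200$, and apply Lemma \ref{sparse} in each of the corresponding cones. The number $K$ of sparse sets obtained is bounded in terms of $n$ and $\vartheta$. One of them has $\B(E)\ge\B(\alpha)/K$, and this exceeds $8\rho/\kappa$ if $s<\B(\alpha)/(64NK)$.

Lemma \ref{epoch} gives a triple $(F,H,D)$ of height less than $\vartheta s$, with $\|F-R\|_s<\eps$. As in \eqref{out}, $H$ sends a point of $T(D)$ with $|\Re w|<\vartheta s$ outside $U$. We conclude by Lemma \ref{uniq} and analytic continuation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
Theorem \ref{A} and Lemma \ref{basic}(iv) give (a)$\Rightarrow$(b) and (a$'$)$\Rightarrow$(b$'$). For $m=0$, Theorem \ref{A} solves \eqref{arnold} with $\varphi$ close to the identity, so $|\varphi^{-1}\circ F\circ\varphi-R-\beta|\le|\beta|/2$. An orbit of rotation vector $\omega$ then forces $\beta=0$. This gives (c) and (c$'$).

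Conversely, a normal form of $Q(\theta,r)=(F(\theta),Ar)$ yields a solution of \eqref{arnold}, by taking the first component at $r=0$. So Theorem \ref{B} excludes (b), (c), (b$'$) and (c$'$) when $\B(\alpha)=\infty$. Theorem \ref{C} excludes (b) and (c) when $0<\B(\alpha)<\infty$.
\end{proof}

\appendix
\section{Elementary properties of $\B$}

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(i)] $\B(E\cup E')\le\B(E)+\B(E')$. For $m=0$, $\B$ vanishes on finite sets and on $\{k:L(k)\le\sqrt{|k|}\}$.
\item[(ii)] If $\B(\alpha,A)<\infty$, then $L(k)$ is finite and $L(k)=o(|k|)$.
\item[(iii)] Condition \eqref{bruno} implies $\B(\alpha)=0$. If $n=1$ and it fails, then $\B(\alpha)=\infty$.
\item[(iv)] Under \eqref{mel}, $\B(\alpha)\le\B(\alpha,A)\le5\B(\alpha)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For subadditivity, add the seminorms. A finite set does not meet $S_j$ for large $j$. If $|k|\ge4^j$ on $S_j\cap E$, take $N_j=2^{1-j}|\cdot|$.

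(ii) No $k$ lies in every $S_j$, since $N_j\ge0$. The $N_j$ converge uniformly on the unit sphere, so \eqref{cut} gives $2^j\le o(1)|k|$ on $S_j$. Apply this with the largest $j$ such that $k\in S_j$.

(iii) Let $K_j=\min_{S_j}|k|\in[1,\infty]$. Seminorms $N_j=t_j|\cdot|$ satisfy \eqref{cut} exactly when $t_j-t_{j+1}\ge2^j/K_j$. Such $t_j$ exist if and only if $\sum2^j/K_j<\infty$, and then they can be taken to tend to $0$. Now $1/K_j$ is comparable to $\sum_{2^p\ge K_j}2^{-p}$. Exchanging the sums shows that $\sum2^j/K_j<\infty$ is equivalent to \eqref{bruno}. For $n=1$ there are no other seminorms.

(iv) The first inequality is obvious. For the second, treat each $\mu\in\mathcal M$ separately and add the seminorms. Those $\mu\ne\pm1$ contribute $0$, as in (i). If $|e^{ik\cdot\omega}+1|\le e^{-2^j}$, then $|e^{2ik\cdot\omega}-1|\le e^{-2^{j-1}}$. So if $N_j$ works for $\mu=1$, then $4N_{j-1}$ works for $\mu=-1$.
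\end{proof}

\begin{lemma}\label{crit}
Let $m=0$ and $E=\bigcup\Sigma_i$, where $L(k)\le2L_i$ on $\Sigma_i$. Suppose that, for large $i$, $L_{i+1}\ge2L_i\ge2$ and there are seminorms $b|\cdot|\ge h_i\ge h_{i+1}$ with
\[
|k|\ge4L_{i-1}^2,\qquad h_i(k)-h_{i+1}(k)\ge L_i\qquad(k\in\Sigma_i).
\]
Then $\B(E)\le4b$.
\end{lemma}

\begin{proof}
Let $j_i$ be the largest integer with $2^{j_i}\le2L_i$. For $j_{i-1}<j\le j_i$ put
\[
N_j=4h_i-2^{j-j_i+1}(h_i-h_{i+1})+2^{1-j}|\cdot| .
\]
These are seminorms, and $N_j-N_{j+1}\ge2^{j-j_i+1}(h_i-h_{i+1})+2^{-j}|\cdot|$. The first term is at least $2^j$ on $\Sigma_i$. The second is at least $2^j$ on the later blocks. For large $i$, the earlier blocks do not meet $S_j$.
\end{proof}

\section{Non-Bruno vectors with $\B=0$}

As in the example of \cite{AC}, we spread the directions of the resonances.

\begin{prop}
For every $n\ge2$ there is $\alpha\in\R^n$ with $\B(\alpha)=0$ which does not satisfy \eqref{bruno}.
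\end{prop}

\begin{proof}
Divide the indices $i\ge1$ into consecutive groups, one for each $q=2,4,8,\dots$. The group $q$ consists of $q^2$ rounds of $q$ indices. We shall choose primitive vectors $k_i$, growing very fast, whose directions $e_1,\dots,e_q$ in each round satisfy $|e_a\cdot e_b|<1-q^{-2}$ for $a\ne b$. This is an open condition, satisfied by equally spaced lines in a plane.

If $i$ is the $a$-th index of round $t\in\{0,\dots,q^2-1\}$, put $L_i=|k_i|/(4q^3)$ and
\[
h_i(x)=\frac{|x|}q+\frac{(1-q^{-2})^t}q\max\Big((1-q^{-2})|x|,\ \max_{b\ge a}|e_b\cdot x|\Big).
\]
These seminorms decrease to $0$, and $h_i(k_i)-h_{i+1}(k_i)\ge L_i$. On the other hand, $\sum L_i/|k_i|=\infty$. By Lemmas \ref{basic}(i) and \ref{crit}, it suffices to find $\alpha$ and $K_0$ such that:
\begin{enumerate}
\item $L(k_i)\ge L_i$ for all $i$;
\item each $k$ with $|k|\ge K_0$ either has $L(k)\le\sqrt{|k|}$, or is a multiple of some $k_i$ and has $L(k)\le2L_i$.
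\end{enumerate}
Note that (2) excludes exact resonances. We obtain $\alpha$ as the limit of Diophantine vectors $\alpha_i$ which satisfy these conditions, with strict inequalities, for $k_1,\dots,k_i$. Any Diophantine $\alpha_0$ starts the induction and determines $K_0$.

Given $\alpha_{i-1}$, choose $k_i$ with $K=|k_i|$ large, and put $\delta=e^{-3L_i/2}$. Take a box within $O(1/K)$ of $\alpha_{i-1}$, with sides $1/K$ along $k_i^\perp$, across which $k_i\cdot\alpha$ runs through $[\delta,2\delta]$ modulo $1$. Pick a point at random in this box. Condition (1) holds. Condition (2) holds for $|k|\le\log^3K$, by continuity and because $\alpha_{i-1}$ is Diophantine. It also holds for the multiples $pk_i$ with $0<|p|\le1/(4\delta)$.

For the other multiples of $k_i$, condition (2) fails with probability $O(e^{-\sqrt{|k|}})$. If $k$ is not parallel to $k_i$, its component orthogonal to $k_i$ has length at least $1/K$, so (2) fails with probability $O(K^2e^{-\sqrt{|k|}})$. The sum of these probabilities over $|k|>\log^3K$ tends to $0$ as $K\to\infty$. Hence the box contains a suitable Diophantine $\alpha_i$.
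\end{proof}

\end{document}
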